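\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{exam}[prop]{Example}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\rH}{\mathrm H}
\newcommand{\bPic}{\mathbf{Pic}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spl}{Spl}
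\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\vol}{vol}

\title[Derived equivalence and rational points]{Derived equivalence and rational points on surfaces over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the existence of a rational point is a derived invariant of smooth projective surfaces over $\bC((t))$ and over every $p$-adic field. In particular this holds for K3 surfaces with arbitrary degeneration. For surfaces over $\bC((s))((t))$ the statement is false.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ and $Y$ be smooth projective geometrically connected surfaces over a field $K$. They are \emph{derived equivalent} if there is a $K$-linear exact equivalence
$$\Phi:D^b(X)\to D^b(Y).$$
Esnault asked, for varieties of any dimension (see \cite{AAFH}), whether this forces
$$X(K)\neq\emptyset\quad\Longleftrightarrow\quad Y(K)\neq\emptyset.$$
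For K3 surfaces the problem was posed by Hassett and Tschinkel \cite{HT17}. Positive answers have been obtained for
\begin{itemize}
\item surfaces over finite fields \cite{LO,Hon};
\item K3 surfaces over $\bR$ \cite{HT17};
\item K3 surfaces over $p$-adic fields, with $p\ge7$ and mild reduction \cite{HT17};
\item K3 surfaces over $\bC((t))$ with mild reduction, or with monodromy of trace $\neq-2$ on $\rH^2$ \cite{HT17};
\item isotrivial K3 surfaces over $\bC((t))$ \cite[Th.~1]{HT22}.
\end{itemize}
The last result is our starting point. We remove the isotriviality hypothesis, the restriction to K3 surfaces, and the restriction on the residue characteristic.

\begin{theo}\label{theo:main}
Let $K$ be a henselian discretely valued field of characteristic zero whose residue field is algebraically closed or finite, or let $K=\bR$. Let $X$ and $Y$ be derived equivalent smooth projective geometrically connected surfaces over $K$. Then $X(K)\neq\emptyset$ if and only if $Y(K)\neq\emptyset$.
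\end{theo}

Thus derived equivalent surfaces over a number field, or over the function field of a complex curve, are locally soluble at exactly the same places. The hypothesis on the residue field cannot be dropped: the conclusion fails over $\bC((s))((t))$, $\bQ_p((t))$ and $\bR((t))$ (Example~\ref{exam:sharp}). It was already known to fail for abelian surface torsors over $\bQ$ \cite{AAFH}, and its analog for twisted K3 surfaces fails over $\bQ_2$ and $\bR$ \cite{ADPZ}. Curves of genus one are treated in \cite{AKW}.

Most of the work concerns K3 surfaces, where we prove a quantitative statement.

\begin{theo}\label{theo:vol}
Let $p$ be any prime, $K/\bQ_p$ a finite extension, and $X,Y$ derived equivalent K3 surfaces over $K$. There are nonzero regular two-forms $\sigma_X,\sigma_Y$ such that, for every finite extension $L/K$,
$$\int_{X(L)}|\sigma_X|=\int_{Y(L)}|\sigma_Y|.$$
\end{theo}

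The degenerations of $X$ and $Y$ are never compared directly. After preliminaries in Section~\ref{sect:gen}, we show in Section~\ref{sect:jac} that the Hilbert schemes $X^{[n]}$ and $Y^{[n]}$ have equal volumes for $n=1+\kappa m^2$, where $\kappa$ is fixed and $m\ge1$. This uses integration along Jacobian fibrations and Tate duality, a method due to Groechenig, Wyss and Ziegler \cite{GWZ} and applied to K3 surfaces with good reduction by Carocci, Orecchia and Wyss \cite{COW}. Theorem~\ref{theo:vol} is the missing case $m=0$. To reach it, we compute the generating series of the volumes in Section~\ref{sect:deg} and recover its coefficients from its poles in Section~\ref{sect:poles}. Section~\ref{sect:points} contains the proof of Theorem~\ref{theo:main}, the counterexample, and some open questions.

\section{Generalities}\label{sect:gen}

Surfaces are smooth, projective and geometrically connected, unless stated otherwise. A bar denotes base change to an algebraic closure, and $\bN=\{1,2,\dots\}$. Equivalences are Fourier--Mukai transforms, and a kernel defines an equivalence if it does so over $\bar K$ \cite{Orl}.

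Until Section~\ref{sect:points}, $K$ is a finite extension of $\bQ_p$, with ring of integers $R$, uniformizer $\pi$ and residue field $k=\bF_q$. Its unramified extension of degree $f$ is $K_f$. The letters $X,Y$ denote K3 surfaces over $K$.

\subsection{Moduli of sheaves}
The following is a form of the Mukai--Orlov theorem over a nonclosed field; compare \cite[\S1]{HT17}.

\begin{prop}\label{prop:moduli}
If $X$ and $Y$ are derived equivalent, there is an equivalence over $K$ whose kernel is a sheaf $\cE$ on $X\times Y$, flat over $Y$, with geometric fibers $\cE_y$ torsion-free and Gieseker stable for a polarization $H$ of $X$.
\end{prop}

\begin{proof}
Let $v=(r,D,s)$ and $(r',D',s')$ be the Mukai vectors of $\Phi^{-1}(\cO_y)$ and $\Phi^{-1}(\cO_Y)$. Then $D'\in\Pic(X)$ and $\gcd(r,s,D\cdot D')=1$. We may compose $\Phi$ with shifts, with twists by $\Pic(X)$, and with the spherical twist in $\cO_X$, which exchanges $r$ and $s$ up to sign. In this way we arrange $r>0$. Twisting by $jD'$ changes $s$ by $jD\cdot D'$ modulo $r$, so we may also assume $\gcd(r,s)=1$.

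For any polarization $H$, semistable sheaves of class $v$ are now stable, and their moduli space $M$ is a K3 surface \cite[Ch.~10]{Huy16}. The complex $\Phi^{-1}(\cO_Y)$ is defined over $K$ and has Euler pairing one with $v$. Hence there is a universal sheaf over $K$ \cite[\S4.6]{HL}, and it induces an equivalence.

Embed $\bar K$ in $\bC$. Both $\rH^2(\bar M)$ and $\rH^2(\bar Y)$ are identified with $v^\perp/v$. This gives a Hodge isometry whose $\ell$-adic realization is Galois equivariant. Composing with a unique sign and a unique element of the Weyl group, we make it preserve ample cones. By uniqueness it is still equivariant. The Torelli theorem realizes it by a unique isomorphism $\bar M\simeq\bar Y$, which therefore descends to $K$.
\end{proof}

\subsection{Volumes}
Normalize Haar measure so that $R$ has measure one. A symplectic form on a smooth $K$-variety $V$ defines a measure on $V(K)$, the absolute value of its Pfaffian. Proper subvarieties have measure zero, and $\vol V(K)>0$ if and only if $V(K)\neq\emptyset$.

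Fix a nonzero two-form $\sigma=\sigma_X$ on $X$. The Hilbert scheme $X^{[n]}$ has a symplectic form which equals $\sum\sigma(x_i)$ at reduced subschemes $\{x_1,\dots,x_n\}$. Put
$$z_n(X/K)=\vol X^{[n]}(K).$$

\subsection{Picard torsors}\label{subsect:pic}
For a smooth projective geometrically connected variety $V$, let
$$\ob:\bPic_V(K)\to\Br(K)\subseteq\bQ/\bZ$$
be the homomorphism whose kernel consists of the classes of line bundles over $K$. We use two classical facts, valid also over $\bR$.
\begin{itemize}
\item (Tate, see \cite[I.3]{Mil}.) For an abelian variety $A$, a class in $\rH^1(K,A)$ which pairs trivially with $\hat A(K)$ is zero.
\item (Lichtenbaum \cite{Lic}.) For a curve $C$ with Jacobian $J$, the restriction of $\ob$ to $J(K)$ is, up to sign, the Tate pairing with the torsor $\bPic^1_C$.
\end{itemize}
Write $\varphi=\exp(2\pi i\ob)$. A Haar measure on $J(K)$ induces a measure on each $\bPic^d_C(K)$.

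\begin{lemm}\label{lemm:curve}
If $C$ has odd genus $g$ then, for every $d$,
$$\int_{\bPic^d_C(K)}\varphi=\vol\bPic^g_C(K).$$
\end{lemm}

\begin{proof}
Suppose $\bPic^g_C$ has a rational point. This class has Euler characteristic one, and its obstruction is killed by its Euler characteristic, so it comes from a divisor over $K$. As $\gcd(g,2g-2)=1$, there is a divisor of degree one. Then $\ob=0$, and both sides equal $\vol J(K)$.

Otherwise $\bPic^1_C(K)=\emptyset$, so $\varphi$ is a nontrivial character of $J(K)$. Since $\bPic^d_C(K)$ is empty or a coset of $J(K)$, both sides vanish.
\end{proof}

\section{Jacobian fibrations}\label{sect:jac}

\subsection{Construction}
Let $h\in\Pic(X)$ be base point free with $h^2=2g-2>0$, and let $u=(0,h,\chi)$. Write $\Spl_X(u)$ for the algebraic space of simple pure sheaves with Mukai vector $u$. It is smooth of dimension $2g$, and $\sigma$ together with Serre duality on $\Ext^1(F,F)$ defines a symplectic form on it \cite{Muk}.

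Let $B\subset|h|$ parametrize smooth curves, and let $\cP^d\to B$ be their relative Picard scheme of degree $d=\chi+g-1$. This is a geometrically irreducible open subspace of $\Spl_X(u)$. At a line bundle $F$ on $C$, the tangent sequence is
\begin{equation}\label{eqn:tangent}
0\to\rH^1(C,\cO_C)\to\Ext^1_X(F,F)\to\rH^0(C,N_{C/X})\to0.
\end{equation}
The first term is isotropic. It pairs with the last by Serre duality, up to sign, via the isomorphism $N_{C/X}\simeq\omega_C$ given by $\sigma$ \cite{Muk,Bea}.

The next lemma is a variant of known bounds for fibers of the support map; see \cite{Yua}.

\begin{lemm}\label{lemm:dense}
$\cP^d$ is dense in $\Spl_X(u)$.
\end{lemm}

\begin{proof}
Work over $\bar K$. The Fitting support gives a morphism $\Spl_X(u)\to|h|=\bP^g$, and $\cP^d$ is the preimage of $B$. It suffices to show that the fibers are isotropic, hence of dimension at most $g$.

Consider a flat family of sheaves over a smooth variety $W$, all supported on a fixed curve $\Gamma$. After a dominant \'etale base change, it has a filtration whose quotients are either constant families or families of skyscraper sheaves along maps $f:W\to\Gamma$. The induced two-form on $W$ comes from the trace of the square of the Atiyah class, so is additive in exact sequences \cite[Ch.~10]{HL}. It is zero for a constant family, and $\pm f^*\sigma=0$ in the second case.
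\end{proof}

\begin{lemm}\label{lemm:fubini}
If $g$ is odd then $\cP^d(K)$ has finite volume, and
$$\int_{\cP^d(K)}\varphi=z_g(X/K).$$
\end{lemm}

\begin{proof}
By \eqref{eqn:tangent}, the volume form on $\cP^d$ is locally over $B$ the product of a top form on $B$ and a translation-invariant form on the fibers, both independent of $d$.

A general $\xi=\{x_1,\dots,x_g\}$ lies on a unique $C\in B$, and $\xi\mapsto\cO_C(\xi)$ is a birational map $X^{[g]}\dashrightarrow\cP^g$. Its differential identifies
$$0\to\textstyle\bigoplus T_{x_i}C\to\bigoplus T_{x_i}X\to\bigoplus N_{C/X}|_{x_i}\to0$$
with \eqref{eqn:tangent}. The identification is given on the right by evaluation of sections of $N_{C/X}\simeq\omega_C$, and on the left by the transpose of evaluation. So the volume forms agree up to sign, and $\vol\cP^g(K)=z_g(X/K)$.

Write $d=ag+b(2g-2)$ with $a\neq0$. The finite map $\cP^g\to\cP^d$, $F\mapsto F^a\otimes\omega_C^b$, pulls back the volume form to a constant multiple of the volume form. The latter is regular on $X^{[g]}$. In characteristic zero, regularity of top forms on smooth proper models descends along generically finite dominant maps. Hence the volume form of $\cP^d$ extends to a smooth compactification, and the volume is finite. Now apply Fubini's theorem and Lemma~\ref{lemm:curve}.
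\end{proof}

\subsection{Comparison of Hilbert schemes}
Assume that $X$ and $Y$ are derived equivalent, and let $\Phi$ be the transform with the kernel $\cE$ of Proposition~\ref{prop:moduli}. It commutes with Serre functors and identifies $\rH^0(\omega_X)$ with $\rH^0(\omega_Y)$ \cite[\S6.1]{Huy06}. Let $\sigma_Y$ correspond to $\sigma_X$. Then $\Phi$ respects the symplectic pairings on $\Ext^1$. Transforms of one-dimensional sheaves are studied in \cite{Yos}; the birational statement we need can be proved directly.

\begin{prop}\label{prop:hilb}
There is an integer $\kappa\ge1$ such that
$$z_n(X/L)=z_n(Y/L),\qquad n=1+\kappa m^2,$$
for all $m\ge1$ and all finite extensions $L/K$.
\end{prop}

\begin{proof}
Let $F$ be a pure one-dimensional sheaf on $\bar X$. It has a two-term locally free resolution and $\cE_y$ is torsion-free, so $\cE_y\otimes^{\mathbf L}F$ is a sheaf supported on a curve. Thus $\Phi(F)$ is locally a complex of vector bundles in degrees $0$ and $1$. Suppose that
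\begin{equation}\label{eqn:theta}
\rH^*(\bar X,\cE_y\otimes F)=0\quad\text{for some }y.
\end{equation}
Then $\hat F=\Phi(F)[1]$ is a pure one-dimensional sheaf whose support misses $y$.

Fix any $y\in Y(\bar K)$. By the Mehta--Ramanathan theorem \cite[\S7.2]{HL}, $\cE_y$ restricts to a semistable bundle on a general curve $C\in|aH|$, for suitable large $a$. By Faltings' criterion \cite{Fal}, there is a nonzero bundle $V$ on $C$ with $\rH^*(\cE_y|_C\otimes V)=0$. Each $V^{\oplus m}$ deforms to a stable bundle with the same property, and this is a simple sheaf on $\bar X$ satisfying \eqref{eqn:theta}. If $v(\cE_y)=(r,D,s)$, the Mukai vectors of all these sheaves lie on the ray through $(0,rH,-H\cdot D)$.

It follows that there is a vector $u=(0,h,\chi)$ on this ray such that, for every $m\ge1$, condition \eqref{eqn:theta} defines a nonempty open subspace $U_m\subset\Spl_X(mu)$. Let $\hat u=(0,\hat h,\hat\chi)$ be the image of $u$ under $\Phi[1]$. It is Galois invariant and $\hat h^2=h^2>0$. Every point $y$ is avoided by an effective divisor proportional to $\hat h$, so $\hat h$ is nef. After replacing $u$ by a multiple, $h$ and $\hat h$ are base point free line bundles over $K$ and $\kappa=h^2/2$ is even.

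The map $F\mapsto\hat F$ from $U_m$ to $\Spl_Y(m\hat u)$ is defined over $K$, injective on geometric points, and bijective on tangent spaces. So it is an open immersion. By Lemma~\ref{lemm:dense} it gives a birational map
$$\cP^d_X\dashrightarrow\cP^{d'}_Y$$
between relative Picard schemes of $|mh|$ and $|m\hat h|$, preserving the symplectic forms. It also preserves $\varphi$. Indeed, $\ob$ is the class of the $\mathbb G_m$-gerbe of sheaves over a point of the moduli space, and $\Phi$ identifies these gerbes. The curves on both sides have odd genus $1+\kappa m^2$, so Lemma~\ref{lemm:fubini}, applied over $L$, finishes the proof.
\end{proof}

\section{Degenerations}\label{sect:deg}

The surface $X$ has a regular proper model over $R$ \cite{CP19}. By Chow's lemma, principalization on regular threefolds \cite[\S4]{CP08} and embedded resolution \cite{CJS}, it has a regular projective model $\cX$ whose reduced special fiber has strict normal crossings. Write
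$$\cX_k=\sum_{i\in I}N_iE_i,\qquad\operatorname{div}(\sigma)=\sum_{i\in I}(\nu_i-1)E_i,$$
where $\sigma$ is viewed as a rational section of $\omega_{\cX/R}$. Put
$$w=\min_i\nu_i/N_i,\qquad\lambda_i=\nu_i-wN_i\ge0.$$
For $\emptyset\neq J\subset I$, let $E_J=\bigcap_{i\in J}E_i$ and $E_J^\circ=E_J\setminus\bigcup_{i\notin J}E_i$.

\subsection{A mass formula}
The link between Hilbert schemes and mass formulas for local fields is due to Wood and Yasuda \cite{WY}. Pagano \cite{Pag} gives a related generating series for motivic integrals. We need a formula in terms of $\cX$ which allows wild ramification.

Reduced subschemes have full measure in $X^{[n]}(K)$. Those isomorphic to $\Spec A$, for an \'etale algebra $A$, are parametrized by the embeddings in $X(A)$ modulo $\Aut(A)$. The symplectic form pulls back to $\operatorname{Tr}_{A/K}\sigma$, whose Pfaffian contributes the discriminant $\mathfrak d_{A/K}$. Decomposing $A$ into fields gives
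\begin{equation}\label{eqn:exp}
\sum_{n\ge0}z_n(X/K)T^n=\exp\Big(\sum_{e,f\ge1}c_e(K_f)\frac{T^{ef}}{f}\Big),
\end{equation}
where
$$c_e(K)=\sum_L\frac{|\mathfrak d_{L/K}|_K}{\#\Aut(L/K)}\int_{X(L)}|\sigma|_L$$
and $L$ runs over isomorphism classes of totally ramified extensions of degree $e$.

\begin{prop}\label{prop:mass}
We have
$$c_e(K)=q^{-1}\sum_J(q-1)^{|J|-1}\,\#E_J^\circ(k)\sum_{\substack{a\in\bN^J\\ \sum a_iN_i=e}}q^{-\sum a_i\nu_i}.$$
\end{prop}

\begin{proof}
Fix $x\in E^\circ_J(k)$ and $a\in\bN^J$ with $\sum a_iN_i=e$. We can write
$$\hat\cO_{\cX,x}=R[[x_1,x_2,x_3]]/(G),\qquad G=\pi-(\text{unit})\prod_{i\in J}x_i^{N_i},$$
and $\sigma$ is a unit times $\prod_{i\in J}x_i^{\nu_i-1}\,dx_1dx_2dx_3/dG$. The set
$$\Omega_L=\{\xi\in\mathfrak m_L^3:\operatorname{ord}_L\xi_i=a_i\text{ for }i\in J\}$$
has measure $\gamma=q^{-3}(q-1)^{|J|}q^{-\sum a_i}$. Let $\mu_L$ be the volume of $\Omega_L\cap\{G=0\}$ for the form $dx_1dx_2dx_3/dG$. We must show that
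\begin{equation}\label{eqn:local}
\sum_L\frac{|\mathfrak d_{L/K}|_K}{\#\Aut(L/K)}\,\mu_L=\frac{q^2}{q-1}\,\gamma.
\end{equation}

For an Eisenstein polynomial $P$ of degree $e$, viewed as a point of $R^e$, put $L_P=K[s]/(P)$. By Serre \cite{Ser}, the set of $P$ with $L_P\simeq L$ has measure
$$\frac{q-1}{q^2}\cdot\frac{|\mathfrak d_{L/K}|_K}{\#\Aut(L/K)}.$$
So \eqref{eqn:local} says that $\int\mu_{L_P}\,dP=\gamma$.

Take $n=em$ with $m$ large. Since $X$ is smooth and there are finitely many $L$, the number of solutions of $G\equiv0$ in $\Omega_L$ modulo $\mathfrak m_L^n=(\pi^m)$ is $q^{2n}\mu_L$ for all $L$. Fix representatives in $R$ for the elements of $k$, including $0$. The classes in $\Omega_{L_P}$ are then represented by $q^{3n}\gamma$ triples $\xi(s)$ of polynomials of degree $<n$ with these coefficients. This set of triples does not depend on $P$.

For each triple, $G(\xi(s))\in R[[s]]$ has constant term of valuation one, and has order $e$ modulo $\pi$. By Weierstrass preparation it is a unit times an Eisenstein polynomial $P_\xi$ of degree $e$. It vanishes in $R[s]/(P,\pi^m)$ exactly when $P\equiv P_\xi\pmod{\pi^m}$, a condition of measure $q^{-n}$. Hence $\int\mu_{L_P}\,dP=q^{-2n}\cdot q^{3n}\gamma\cdot q^{-n}=\gamma$.
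\end{proof}

\subsection{Minimal models}
We shall need bounds for the odd cohomology of strata lying on components with $\lambda_i=0$. Let $S=\sum E_i$ and $\Lambda=\sum\lambda_iE_i$, so that $K_\cX+S\sim_\bQ\Lambda$.

\begin{lemm}\label{lemm:mmp}
There is a birational contraction $\cX\dashrightarrow\cX'$ to a projective model, with reduced special fiber $S'$, such that $(\cX',S')$ is $\bQ$-factorial and dlt, and the components of $S'$ are the transforms of the $E_i$ with $\lambda_i=0$.
\end{lemm}

\begin{proof}
We run the $(K_\cX+S)$-minimal model program over $R$, following Hacon and Witaszek \cite[Th.~1.6]{HW}. We recall why each step is available in mixed characteristic, for every $p$, keeping the same notation for the intermediate models.

The cone of curves is generated by the cones of the normalized components of $S$. Suppose $\Lambda$ is not nef. Adjunction and the cone theorem for surfaces \cite{Tan} give a $\Lambda$-negative extremal ray with a nef supporting divisor $M$. Some component $S_1$ of $\Lambda$ is negative on the ray. As $\cX_k\equiv0$, some component $S_2$ of $S$ is positive on it.

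For small $\epsilon>0$ the divisor $M-\epsilon S_1$ is ample. So $M$ is ample on the generic fiber and its exceptional locus lies in $S_1$. The restriction $M|_{S_1}$ is semiample, by the base point free theorem for surfaces \cite{Tan} and because the normalization of $S_1$ is a universal homeomorphism \cite[\S2]{TY}. A nef line bundle which is semiample on its exceptional locus and in characteristic zero is semiample \cite{Wit}. Hence the ray can be contracted.

If the contraction is small, lower slightly the coefficients of the components other than $S_1,S_2$. We get a three-dimensional pl-flipping contraction with a relatively ample divisor in the reduced boundary. Such flips exist by \cite[Th.~1.3]{TY} and the paragraph following it. All flipping curves lie in $S$, so the program stops by special termination \cite{Fuj}.

Each step is an isomorphism off the support of $\Lambda$, so the components with $\lambda_i=0$ survive. At the end, the transform of $\Lambda$ is nef, effective, and supported on a proper subset of the connected special fiber. It vanishes by Zariski's lemma.
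\end{proof}

\begin{prop}\label{prop:genus}
Suppose that $\lambda_i=0$ and $j\ne i$.
\begin{enumerate}
\item If $\lambda_j=0$, the components of $\bar E_i\cap\bar E_j$ have genus at most one.
\item Assume that no two components with $\lambda=0$ meet. Then $b_1(\bar E_i)=0$. If moreover $\lambda_j<1/2$, the components of $\bar E_i\cap\bar E_j$ have genus at most $2/(1-2\lambda_j)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E$ be a component of $\bar E_i$, and $W$ the normalization of the corresponding component of $\bar S'$. For sufficiently divisible $m$, the form $\pi^{-mw}\sigma^{\otimes m}$ has divisor $m(\Lambda-S)$ on $\cX$ and $-mS'$ on $\cX'$. Taking its residue shows that
$$\Big(E,\ \sum_{j\neq i}(1-\lambda_j)E_j|_E\Big)\quad\text{and}\quad(W,\Diff)$$
are crepant birational, with numerically trivial log canonical class. The different $\Diff$ is effective \cite[\S4.1]{Kol}. Pass to the minimal resolution of $W$ and contract $(-1)$-curves. This gives a smooth minimal surface $W_0$ with an effective divisor $\Delta_0\equiv-K_{W_0}$. A component of $E\cap\bar E_j$ of genus $g>0$ is birational to a curve $C\subset W_0$, whose coefficient in $\Delta_0$ is $c=1-\lambda_j$.

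If $c=1$ then $(K_{W_0}+C)\cdot C=-(\Delta_0-C)\cdot C\le0$, which proves (1).

In case (2) all the pairs $(W,\Diff)$ are klt. Thus the exceptional curves of a resolution of $W$ form trees of rational curves, and $b_1(E)=b_1(W)$. Also $S'$ is regular in codimension one \cite[Th.~2.31]{Kol}, so normalization changes it at finitely many points and $\rH^1(\bar S',\bQ_\ell)\to\rH^1(W,\bQ_\ell)$ is onto. By normality, $\pi_1(\bar S')=\pi_1(\cX'_{R^{\rm ur}})$ is a quotient of $\pi_1(X_{K^{\rm ur}})=\operatorname{Gal}(\bar K/K^{\rm ur})$. It is finite, because a closed point of $X_{K^{\rm ur}}$ extends over a strictly henselian valuation ring and its Galois group maps trivially. Hence $b_1(E)=0$.

Finally let $c>1/2$ and $y=1/(2c-1)\ge1$. We must show $g\le2y$. Since $\Delta_0\ne0$ and $b_1=0$, the surface $W_0$ is rational. If $W_0=\bP^2$ then $\deg C\le3/c<6$. In degree four, $g\le3$ and $y\ge2$. In degree five, $g\le6$ and $y\ge5$. In lower degrees $g\le1$.

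Otherwise $W_0$ is a Hirzebruch surface, with fiber $F$ and minimal section $\Sigma$, $\Sigma^2=-n$. Write $C\equiv a\Sigma+bF$. Then
$$a\ge2,\quad b\ge an,\quad ca\le2,\quad cb\le n+2,\quad g\le(a-1)\big(b-1-\tfrac{an}2\big).$$
So $a\in\{2,3\}$ and $b\le2a/(ca-1)$. For $a=2$ we get $g\le(1-c)b+1\le2y-1$. For $a=3$ we have $c\le2/3$, and
$$g\le(2-3c)b+4\le\frac6{3c-1}-2\le2y-2.$$
This proves (2).
\end{proof}

\section{Pole analysis}\label{sect:poles}

In the case of good reduction, \eqref{eqn:exp} is G\"ottsche's series. Its version for Betti numbers is essentially a Jacobi form of negative index, and such forms are determined by their poles (cf.\ \cite{BCR}). We prove a substitute for this fact which does not require modularity.

\subsection{An infinite product}
Let $\cW\subset\bC^*$ be the group generated by $q$ and the Frobenius eigenvalues of the smooth projective varieties $E_J$. When two surfaces are considered, we include the eigenvalues for both. By Deligne's theorem, $|\alpha|\in q^{\frac12\bZ}$ for $\alpha\in\cW$. Proposition~\ref{prop:mass} and the trace formula give finite sums
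$$c_e(K_f)=\sum_{\alpha\in\cW}m_{e,\alpha}\alpha^f,\qquad m_{e,\alpha}\in\bZ,$$
in which only $\alpha$ with $|\alpha|\le q^{1-we}$ occur. Put
$$\mathbf Z_X=\prod_{e,\alpha}(1-[\alpha]T^e)^{-m_{e,\alpha}}\in\bZ[\cW][[T]].$$
By \eqref{eqn:exp}, the substitution $[\alpha]\mapsto\alpha^f$ turns $\mathbf Z_X$ into $\sum z_n(X/K_f)T^n$.

We use a different substitution. Let $\mathbb K$ be the completion of the field of Puiseux series in $\tau$ over $\bC$, with $|\tau|=q^{-1}$. Fix a character $\theta:\cW\to\bC^*$ of finite order, and let $Z_X\in\mathbb K[[T]]$ be the image of $\mathbf Z_X$ under
\begin{equation}\label{eqn:subst}
[\alpha]\mapsto\theta(\alpha)\,\tau^{-\log_q|\alpha|}.
\end{equation}
The product defining $Z_X$ converges to a meromorphic function on the disc $|T|<q^w$. Its poles have the form $\zeta\tau^{-a}$, with $\zeta$ a root of unity and $a\in\bQ$. Each smaller closed disc contains finitely many of them.

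For any power series $Z$ with these properties, let $Z^{(a)}$ be the sum of its principal parts at the poles of absolute value $q^a$. Writing $[T^n]$ for Taylor coefficients at the origin, we have
$$[T^n]Z^{(a)}=\tau^{an}Q_a(n)\qquad(n\ge0),$$
where $Q_a$ is a quasi-polynomial, that is, a polynomial on each residue class modulo some integer.

\subsection{Decay near the boundary}

\begin{prop}\label{prop:polar}
For every $n\ge0$,
$$[T^n]Z_X=\lim_{b\to w^-}\ \sum_{a<b}[T^n]Z_X^{(a)},$$
where $b$ runs through irrational numbers.
\end{prop}

\begin{proof}
The series $Z_X-\sum_{a<b}Z_X^{(a)}$ is the part of nonnegative degree in the Laurent expansion of $Z_X$ on $|T|=q^b$. Its $n$th coefficient is therefore bounded by $q^{-bn}\|Z_X\|_b$, where $\|\cdot\|_b$ is the Gauss norm on this circle. Put $b=w-\mu$. The norm is multiplicative, so $\|Z_X\|_b=q^{-\Theta(\mu)}$ with
$$\Theta(\mu)=\sum_{e,\alpha}m_{e,\alpha}\big(\log_q|\alpha|+ew-e\mu\big)_+,\qquad x_+=\max(x,0).$$
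It suffices to show that $\Theta(\mu)\to+\infty$ as $\mu\to0^+$.

Call a connected component $V$ of some $\bar E_J$ a \emph{stratum}, and write $J=J(V)$. Expand $q^{-1}(q-1)^{|J|-1}\#E_J^\circ(k)$ in Frobenius eigenvalues. Each stratum $V$ with $J(V)=J$ contributes one term of absolute value $q$, and $b_1(V)$ terms of absolute value $q^{1/2}$ with a minus sign. All other terms have absolute value at most one and do not affect $\Theta$. Thus Proposition~\ref{prop:mass} gives
$$\Theta(\mu)=\sum_V\sum_{a\in\bN^{J(V)}}\phi_V\Big(\sum_ia_i(\lambda_i+\mu N_i)\Big),$$
where
$$\phi_V(x)=(1-x)_+-b_1(V)\big(\tfrac12-x\big)_+.$$
Let $\delta(V)$ be the number of $i\in J(V)$ with $\lambda_i=0$, and let $\delta\in\{1,2,3\}$ be its maximum. The contribution of $V$ is $O(\mu^{-\delta(V)})$.

Suppose $\delta\ge2$. A stratum with $\delta(V)=\delta$ is a point or, by Proposition~\ref{prop:genus}(1), a curve with $b_1\le2$. So $\phi_V\ge0$ on $[0,\infty)$ and $\phi_V\ge1/4$ on $[1/4,3/4]$. At least one such stratum has $\lambda_i=0$ for all $i\in J(V)$. It contributes at least a positive multiple of $\mu^{-\delta}$, and $\Theta(\mu)\to+\infty$.

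Suppose $\delta=1$. The sum over the index with $\lambda_i=0$ is a Riemann sum, and
$$\lim_{\mu\to0^+}\mu\,\Theta(\mu)=\sum_{\lambda_i=0}\frac1{2N_i}\sum_{V\subset\bar E_i}\ \sum_{a\in\bN^{J(V)\setminus\{i\}}}\psi_V\Big(\sum_ja_j\lambda_j\Big),$$
where
$$\psi_V(x)=(1-x)_+^2-b_1(V)\big(\tfrac12-x\big)_+^2.$$
By Proposition~\ref{prop:genus}(2), each surface $V$ gives $\psi_V(0)=1$. Points give nonnegative terms. So does a curve $V\subset\bar E_i\cap\bar E_j$, because for $\lambda_j\le x<1/2$,
$$\Big(\frac{1-x}{1/2-x}\Big)^2=\Big(1+\frac1{1-2x}\Big)^2\ge\frac4{1-2\lambda_j}\ge b_1(V).$$
The limit is therefore positive.
\end{proof}

\subsection{From Hilbert schemes to surfaces}
Let $\kappa$ be as in Proposition~\ref{prop:hilb}, and put $n_m=1+\kappa m^2$.

\begin{lemm}\label{lemm:sparse}
Let $Z\in\mathbb K[[T]]$ be meromorphic on $|T|<q^w$, with poles of the form $\zeta\tau^{-a}$. If $[T^{n_m}]Z=0$ for all $m\ge1$, then $[T^{n_m}]Z^{(a)}=0$ for all $a<w$ and all $m\ge0$.
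\end{lemm}

\begin{proof}
Fix $b<w$ and $m\ge0$. Let $M$ be a common period of the $Q_a$ with $a\le b$, and let $P_a$ be the polynomial which agrees with $Q_a$ on the class of $n_m$ modulo $M$. The series $Z-\sum_{a\le b}Z^{(a)}$ converges on $|T|\le q^b$. Hence
$$\Big|\sum_{a\le b}\tau^{an}P_a(n)\Big|=o(q^{-bn})\qquad\text{for }n=n_{m+jM},\ j\to\infty.$$
The residue field of $\mathbb K$ has characteristic zero, so a nonzero polynomial has constant nonzero absolute value at all large integers. The least $a$ with $P_a\neq0$ would thus give a dominant term violating this estimate. So all $P_a$ vanish, and $Q_a(n_m)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:vol}]
Proposition~\ref{prop:hilb} holds over all finite extensions, so we may assume $L=K$. Apply it to the fields $K_f$. The functions $f\mapsto\alpha^f$ are linearly independent, so $\mathbf Z_X$ and $\mathbf Z_Y$ have the same coefficient of $T^{n_m}$ for $m\ge1$. The same is then true of $Z_X$ and $Z_Y$.

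We may assume $w_X\le w_Y$. Lemma~\ref{lemm:sparse}, applied to $Z_X-Z_Y$, gives
$$[T^{n_m}]Z_X^{(a)}=[T^{n_m}]Z_Y^{(a)}\qquad(a<w_X,\ m\ge0).$$
If $w_X=w_Y$, Proposition~\ref{prop:polar} yields $[T^1]Z_X=[T^1]Z_Y$.

If $w_X<w_Y$, the sum $P=\sum_{a<w_X}Z_Y^{(a)}$ is finite, and Proposition~\ref{prop:polar} for $X$ gives $[T^{n_m}]Z_X=[T^{n_m}]P$ for all $m\ge0$. So Lemma~\ref{lemm:sparse} applies to $Z_Y-P$, and shows that $[T^1]Z_Y^{(a)}=0$ for $w_X\le a<w_Y$. Proposition~\ref{prop:polar} for $Y$ now gives $[T^1]Z_Y=[T^1]P=[T^1]Z_X$.

Since $\cW$ is finitely generated, the substitutions \eqref{eqn:subst} separate the elements of $\bZ[\cW]$ as $\theta$ varies. Hence $[T^1]\mathbf Z_X=[T^1]\mathbf Z_Y$, and $z_1(X/K)=z_1(Y/K)$.
\end{proof}

\section{Rational points}\label{sect:points}

\subsection{Local fields}
We prove Theorem~\ref{theo:main} when $K$ is $p$-adic or $\bR$. Let $X$ and $Y$ be arbitrary derived equivalent surfaces, and assume $X(K)\ne\emptyset$. Then $X(K)$ is Zariski dense, by the implicit function theorem. The division into cases follows the classification of complex Fourier--Mukai partners \cite{BM01,Kaw}. Recall that $\omega_X$ and $\omega_Y$ have the same order \cite[Prop.~4.1]{Huy06}, and that the canonical class of a surface is numerically trivial only if it is torsion.

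\medskip
\noindent\textbf{Canonical class of infinite order.}
For $x\in X(\bar K)$ let $C_x$ be the reduced support of $\Phi(\cO_x)$. It is nonempty and connected, since $\Phi(\cO_x)$ is simple. As $\Phi(\cO_x)\otimes\omega_Y\simeq\Phi(\cO_x)$, the bundle $\omega_Y$ has degree zero on every curve in $C_x$. In particular $C_x\neq\bar Y$. Likewise, for each $y$ the set $\{x:y\in C_x\}$, which is the support of $\Phi^{-1}(\cO_y)$, is a proper closed subset of $\bar X$.

If $C_x$ is a point for some $x\in X(K)$, that point is rational. Otherwise take a general $x\in X(K)$. The curve $C=C_x$ is then a general member of a family without base points. So its components have nonnegative self-intersection, and $C\cap C_{x'}$ is finite for general $x'$. This finite set is the support of $R\mathcal Hom(\Phi\cO_x,\Phi\cO_{x'})$, a complex without hypercohomology, so it is empty. Thus $C^2=0$. Being connected, $C$ is geometrically irreducible, and it has arithmetic genus one.

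If $C$ is singular, its unique singular point is rational. If $C$ is smooth, consider $\Phi(\cO_X)^\vee\otimes\Phi(\cO_x)$. This complex is defined over $K$, supported on $C$, and has Euler characteristic one. By d\'evissage and Riemann--Roch, $C$ has a divisor of degree one, hence a rational point.

\medskip
\noindent\textbf{K3 surfaces.}
Here $Y$ is also a K3 surface \cite[Cor.~10.2]{Huy06}. For $p$-adic $K$, Theorem~\ref{theo:vol} shows that $Y(K)$ has positive volume. The real case is in \cite[\S3]{HT17}.

\medskip
\noindent\textbf{Abelian surfaces.}
Now $X$ is an abelian surface and $Y$ is a torsor under an abelian surface $A$. Let $\xi\in\hat A(K)=\bPic^0_Y(K)$, represented by a line bundle $M$ on $\bar Y$. The conjugate by $\Phi$ of the functor $-\otimes M$ is a translation of $\bar X$ composed with a twist by an element of $\Pic^0(\bar X)$ \cite{Orl}. Both are Galois invariant, and both are defined over $K$ because $X(K)\neq\emptyset$. Conjugating back, we find that $M$ descends to $Y$. So $\ob$ vanishes on $\hat A(K)$.

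Choose a smooth ample curve $C\subset Y$, with Jacobian $J$. The inclusion extends to a map of torsors $\bPic^1_C\to Y$ over a homomorphism $J\to A$, which is dual to restriction of line bundles. By Section~\ref{subsect:pic} and functoriality of the Tate pairing,
$$\langle\xi,[Y]\rangle=\pm\langle\xi|_C,[\bPic^1_C]\rangle=\pm\ob(\xi)=0$$
for all $\xi$. Hence $[Y]=0$ in $\rH^1(K,A)$.

\medskip
\noindent\textbf{Canonical class of order $n>1$.}
Fix $x\in X(K)$, and a trivialization of $\omega_X^n$ whose value at $x$ is an $n$th power. The associated cyclic \'etale cover $\tilde X$ has a rational point and trivial canonical class.

Let $P$ be the kernel of $\Phi$, and put $M=\omega_X^{-1}\boxtimes\omega_Y$. Commutation with Serre functors gives an isomorphism $P\otimes M\simeq P$ over $K$. Since $\operatorname{End}(P)=K$, its $n$th iterate is induced by a trivialization of $M^n$. This determines a trivialization of $\omega_Y^n$, hence a cover $\tilde Y\to Y$. It also makes $P$ a module over the \'etale algebra $\bigoplus_{i=0}^{n-1}M^i$, whose spectrum is $(\tilde X\times\tilde Y)/\mu_n$. Modules in the derived category over a finite \'etale algebra come from its spectrum \cite{Bal}. So $P$ is the direct image of a complex on this quotient.

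The pullback of that complex to $\tilde X\times\tilde Y$ is, over $\bar K$, the kernel of the lifted equivalence of Bridgeland and Maciocia \cite{BM17}; see also \cite[\S7.3]{Huy06}. Thus $\tilde X$ and $\tilde Y$ are derived equivalent over $K$. By the two preceding cases $\tilde Y(K)\neq\emptyset$, and so $Y(K)\ne\emptyset$.

\subsection{Henselian fields}
Let $K$ be a henselian field as in Theorem~\ref{theo:main}. A smooth variety has a point over $K$ if and only if it has one over the completion \cite[\S3.6]{BLR}. So we may assume that $K$ is complete. The case of a finite residue field has been settled, so let the residue field $k$ be algebraically closed.

Suppose $X(K)\ne\emptyset$. Spread out $X$, $Y$, a point of $X$, and the mutually inverse kernels of $\Phi$ and $\Phi^{-1}$ over a finitely generated $\bQ$-algebra $A\subset K$. Let $\cY\to\Spec A$ be the family obtained from $Y$. Call a field $F$ of characteristic zero \emph{good} if every $F$-point of $\Spec A$ lifts to $\cY$. We must show that $K$ is good.

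Being good is a first-order property. We have shown that $p$-adic fields are good. Hence so are all algebraic extensions of $\bQ_p$, including the finite extensions of $\bQ_p^{\rm ur}$. We now use the Ax--Kochen--Ershov theorem \cite{vdD}: among henselian fields which have residue characteristic zero, or are unramified with perfect residue field, the theory of the field is determined by those of its residue field and value group.

If $k$ has characteristic zero, as for $K=\bC((t))$, then $K$ is elementarily equivalent to a nonprincipal ultraproduct of the fields $\bQ_p^{\rm ur}$, and so is good. If $k$ has characteristic $p$, then $K$ is an extension of some finite degree $e$ of $W(k)[1/p]$, which is elementarily equivalent to $\bQ_p^{\rm ur}$. The statement that all extensions of degree $e$ are good is again first-order, so $K$ is good. Theorem~\ref{theo:main} is proved.

\subsection{Other residue fields}

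\begin{exam}\label{exam:sharp}
Let $k$ be a field of characteristic zero, and $f\in k[x]$ a separable quartic such that the smooth projective curve $E:y^2=f(x)$ has no $k$-point. For $k=\bR$ take $f=-(x^4+1)$. If $k$ is discretely valued with uniformizer $s$, take $f=s(x^4-s^2)$: its leading coefficient and all its values have odd valuation.

Over $K=k((t))$, consider the genus two curve
$$C:\ y^2=f(x)(x^2-t).$$
The surfaces $\bPic^0_C$ and $\bPic^1_C$ are derived equivalent over $K$ \cite[Th.~2]{AAFH}, and the first has a rational point. We claim that the second has none.

Since $f(0)\neq0$, the equation defines a regular model of $C$, whose special fiber is geometrically integral with normalization $E$. As $\Br(K^{\rm ur})=0$, a point of $\bPic^1_C(K)$ gives a line bundle of degree one on $C_{K^{\rm ur}}$ with Galois invariant class. This bundle extends uniquely to the model. Its pullback to $\bar E$ is a Galois invariant class of degree one, that is, a point of $E(k)$. This is a contradiction.
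\end{exam}

Our arguments leave several questions open. We do not know whether there is a similar example with K3 surfaces over $\bC((s))((t))$; the duality behind Lemma~\ref{lemm:curve} is not available there. We have not treated $\bF_q((t))$, where the finiteness in Lemma~\ref{lemm:fubini} would need a different proof. Finally, does Theorem~\ref{theo:main} hold in dimension three, and in particular for Calabi--Yau threefolds?

\end{document}
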